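\documentclass[12pt]{amsart}

\usepackage{fullpage,amsmath,amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\bT}{\mathbf T}
\newcommand{\e}{\varepsilon}
\newcommand{\cn}[1]{\|#1\|_{\mathrm c}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{Property (T) in ultraproducts of factors with the Haagerup property}
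\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a property (T) subfactor of an ultraproduct of II$_1$ factors with the Haagerup property lies in an ultraproduct of matrix subalgebras. This confirms a conjecture of Peterson, with no assumption on the relative commutant, and it remains true for the Haagerup property relative to an amenable subalgebra. It follows that no such factor is elementarily equivalent to a property (T) factor or to a matrix ultraproduct.
\end{abstract}

\maketitle

\section{Introduction}

Farah, Hart and Sherman \cite{FHS} axiomatized II$_1$ factors in a logic for metric structures and showed that questions about isomorphism of ultrapowers can be answered by examining theories. The link is supplied by \L o\'s's theorem and countable saturation: a configuration occurs in an ultrapower exactly when it occurs approximately in the original algebra. We use this link to study the Haagerup property. Our main result (Theorem~\ref{T.main}) locates the property (T) subalgebras of an ultraproduct of factors with the Haagerup property, and Theorem~\ref{T.theory} draws from it a restriction on the theories of these factors.

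By an argument of Connes and Jones \cite{CJ}, a factor with the Haagerup property has no II$_1$ subfactor with property (T). Its ultrapower does have such subfactors. For instance, the finite quotients of $\SL_3(\bbZ)$ give an embedding of $L(\SL_3(\bbZ))$ into the ultrapower of any II$_1$ factor. We show that finite-dimensional approximation is the only source of examples. If the II$_1$ factors $M_n$ have the Haagerup property and $N\subseteq\prod_{\cU}M_n$ is a subfactor with property (T), then there are finite-dimensional subfactors $A_n\subseteq M_n$ with
\[
\textstyle N\subseteq \prod_{\cU}A_n .
\]
It is enough that each $M_n$ have the Haagerup property relative to an amenable subalgebra, so the result covers all group measure space factors of groups with the Haagerup property. Consequently none of these factors is elementarily equivalent to a property (T) factor, to an ultraproduct of matrix algebras, or to a locally universal factor (Corollary~\ref{C.ee}).

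The closest earlier work is due to Peterson \cite{Pet}. He proved the displayed conclusion for ultrapowers of free group factors, assuming that the relative commutant of $N$ is a factor \cite[Theorem~1.3]{Pet}, and showed that free group factors are elementarily equivalent neither to property (T) factors nor to matrix ultraproducts. His method extends to finite tensor products of factors having a weakly coarse malleable deformation. Immediately after his Theorem~1.3 he conjectures that it holds for all II$_1$ factors with the Haagerup property. Theorem~\ref{T.main} proves this conjecture and removes the assumption on the relative commutant. We do not claim that our hypothesis covers all the factors treated in \cite{Pet}.

The difficulty is that lifts of the generators of $N$ are rigid only up to a small error, while there is no bound on how slowly the eigenvalues of a compact deformation decay. Any argument that loses a little at each scale will therefore lose everything. We first find projections of trace close to $1$ on which the lifts have a spectral gap in operator norm, simultaneously in all bimodules (\S\ref{S.gap}). Inside these projections we choose a deformation of almost minimal size. If the lifts had no almost central vectors in the coarse bimodule, then averaging would produce a smaller deformation (\S\ref{S.central}). From the resulting almost central vectors we construct the matrix algebras (\S\ref{S.main}).

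Three ideas are borrowed. Improving an almost invariant object of minimal size is Kun's method for sofic approximations of Kazhdan groups \cite{Kun}, which Alekseev, Liu and Thom extended to matrix ultraproducts \cite{ALT}. The functional $\Phi_j$ in Lemma~\ref{L.cut} and the computation of its derivative are adapted from \cite[\S3.1]{ALT}, where they serve to orthogonalize projections. The passage from coarse central vectors to matrix algebras in an ultraproduct is due to Peterson, following Connes \cite{Con} and Haagerup \cite{Haa}; we give a short proof of the form we need, in the spirit of \cite{Po86}.

We now fix some terminology. A tracial von Neumann algebra $M$ carries a faithful normal tracial state $\tau$, and $\|x\|_p=\tau(|x|^p)^{1/p}$. Throughout, $\cU$ is a nonprincipal ultrafilter on $\bbN$, the $M_n$ are II$_1$ factors with separable predual, and $\cM=\prod_{\cU}M_n$ is their tracial ultraproduct. Limits in $n$ and the notation $o(\cdot)$ refer to $\cU$, and ``most $n$'' means all $n$ in some member of $\cU$. An algebra is \emph{Connes embeddable} if it has a trace-preserving embedding into a tracial ultraproduct of matrix algebras. We write $\lambda(x)$ for left multiplication by $x$ on $L^2(M)$, and $e_B$ for the projection onto $L^2(B)$ when $B\subseteq M$.

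\section{Bimodules}

The purpose of this section is to state our two hypotheses, one of rigidity and one of deformability, in the form in which they will be used.

An \emph{$M$-bimodule} is a Hilbert space $\cH$ with commuting normal left and right actions of~$M$. A vector $\xi\in\cH$ has densities $l_\xi,r_\xi\in L^1(M)_+$ defined by
\[
\tau(l_\xi x)=\langle x\xi,\xi\rangle,\qquad \tau(r_\xi x)=\langle \xi x,\xi\rangle ,
\]
and we put $m_\xi=l_\xi+r_\xi$. The vector is \emph{bounded} if $m_\xi\in M$. Bounded vectors form a dense subspace which is invariant under both actions. The \emph{coarse bimodule} $\cC(M)$ is the space of Hilbert--Schmidt operators on $L^2(M)$, with $x\cdot T\cdot y=\lambda(x)T\lambda(y)$. The span $\cC_0(M)$ of the operators $\lambda(x)e_{\bbC}\lambda(y)$ is dense in $\cC(M)$ and consists of bounded vectors.

\subsection{Energy}
A \emph{tuple} will mean a tuple $u=(u_1,\dots,u_h)$ of unitaries whose second half consists of the adjoints of its first half. Lifts of tuples are always taken to be of the same form. For a vector $\xi$ in a bimodule put
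\[
P\xi=\frac12\xi+\frac1{2h}\sum_j u_j\xi u_j^*,\qquad \Delta=1-P,\qquad
\cE(\xi)=\langle\Delta\xi,\xi\rangle=\frac1{4h}\sum_j\|[u_j,\xi]\|^2 .
\]
Then $0\leq\Delta\leq1$, so $\cE^{1/2}$ is a seminorm dominated by the norm. For a projection $g\in M$ we denote by $P_g$ and $\Delta_g$ the compressions of $P$ and $\Delta$ to $g\cH g$.

We use two inequalities for positive $L^2$ elements $x,y$ of a semifinite algebra. One is the Powers--St\o rmer inequality $\|x-y\|_2^2\leq\|x^2-y^2\|_1$. The other is \cite[Lemma~1.2.6]{Con}:
\[
\int_0^\infty\|1_{(s,\infty)}(x^2)-1_{(s,\infty)}(y^2)\|_2^2\,ds\leq\|x-y\|_2\|x+y\|_2 .
\]
Taking $y=u_jxu_j^*$ and summing over $j$, we obtain for positive $x$ in $M$ or in $\cC(M)$
\begin{equation}\label{E.coarea}
\int_0^\infty\cE\big(1_{(s,\infty)}(x^2)\big)\,ds\leq\|x\|_2\,\cE(x)^{1/2}.
\end{equation}

\subsection{Kazhdan tuples}

\begin{definition}
A tuple $u$ in a tracial von Neumann algebra is a \textbf{Kazhdan tuple} if there is $\kappa\in(0,1)$ such that on every $W^*(u)$-bimodule the spectrum of $\Delta$ lies in $\{0\}\cup[\kappa,1]$. We call $\kappa$ a \textbf{gap} for $u$.
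\end{definition}

If $p\neq0$ is a projection commuting with $u$, then $up$ is a Kazhdan tuple in the corner by~$p$, because $W^*(u)p$ is a quotient of $W^*(u)$.

\begin{example}\label{Ex.T}
(1) The image of a finite symmetric generating tuple of a group with property (T), under any homomorphism into $U(M)$, is a Kazhdan tuple.

(2) Every II$_1$ factor $N$ with property (T) is generated by a Kazhdan tuple. Indeed, by \cite[Proposition~1]{CJ} there are a finite set $F\subseteq N$ and $c>0$ such that $\max_{y\in F}\|[y,\xi]\|\geq c\|\xi\|$ whenever $\xi$ is orthogonal to the central vectors of an $N$-bimodule. Take a tuple $u$ whose span contains $F$. Then $\Delta$ has a uniform gap and its kernel consists of $N$-central vectors. Applying the last fact to the Jones projection of $W^*(u)\subseteq N$ gives $W^*(u)=N$.
\end{example}

\subsection{Markov maps}
A \emph{Markov map} on $M$ is a completely positive map $\varphi$ with $\varphi(1)\leq1$ and $\tau(\varphi(x)y)=\tau(x\varphi(y))$ for all $x,y$. It extends to a self-adjoint contraction on $L^2(M)$. A \emph{vector for $\varphi$} is a vector $\xi$ in some bimodule such that
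\[
\langle x\xi y,\xi\rangle=\tau(\varphi(x)y)\qquad(x,y\in M).
\]
The GNS construction provides one, and $l_\xi=r_\xi=\varphi(1)$. Expanding the inner product gives the following.

\begin{lemma}\label{L.average}
Let $\xi$ be a vector for a Markov map $\varphi$, let $a_k\in M$ be finitely many contractions, and let $c_k\geq0$ have sum $1$. Put $T_{kl}(x)=a_l^*xa_k$. Then $\sum_{k,l}c_kc_lT_{kl}^*\varphi T_{kl}$ is a Markov map, and $\sum_kc_ka_k\xi a_k^*$ is a vector for it. \qed
\end{lemma}

If $p$ is a projection and $\varphi(1)\leq p$, then $\xi=p\xi p$. In this case we define the \emph{defect}
\[
\df(p,\varphi)=\tau(p)-\|\xi\|^2+\cE(\xi).
\]
In terms of $\varphi$ alone,
\begin{equation}\label{E.defect}
\df(p,\varphi)=\frac12\big(\tau(p)-\langle\varphi p,p\rangle\big)+\frac1{2h}\sum_j\big(\tau(p)-\langle\varphi(pu_jp),pu_jp\rangle\big).
\end{equation}
Since $\|pu_jp\|_2^2\leq\tau(p)$ and $1-s^k\leq k(1-s)$ on $[-1,1]$, it follows that
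\begin{equation}\label{E.power}
\df(p,\varphi^k)\leq k\,\df(p,\varphi).
\end{equation}

\subsection{Soft factors}
We measure the size of a bounded operator $G$ on $L^2(M)$ by
\[
\cn G=\sup\Big\{\Big|\sum_i\langle Gx_i,y_i\rangle\Big| : x_i,y_i\in M,\ \Big\|\sum_ix_i\otimes\bar y_i\Big\|_{\min}\leq1\Big\}\in[0,\infty].
\]
Here $\|\sum x_i\otimes\bar y_i\|_{\min}$ is the norm in $M\otimes_{\min}\overline M$. It equals the norm of the operator $\zeta\mapsto\sum x_i\cdot\zeta\cdot y_i^*$ on $\cC(M)$. If $T\colon M\to M$ is completely contractive and bounded on $L^2(M)$, then $T\otimes\overline T$ is contractive for the minimal norm, and so
\begin{equation}\label{E.cb}
\cn{T^*GT}\leq\cn G .
\end{equation}
We say that a positive operator $G$ \emph{controls} a Markov map $\varphi$ if
\[
\|\varphi v\|_2\leq\tfrac1{100}\|v\|_2+\langle Gv,v\rangle^{1/2}\qquad(v\in L^2(M)).
\]

\begin{definition}
A II$_1$ factor with separable predual is \textbf{soft} if its identity map is the pointwise $\|\cdot\|_2$-limit of a net of Markov maps, each of which is controlled by some $G\geq0$ with $\cn G<\infty$.
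\end{definition}

If $G$ controls $\varphi$ and $T(x)=pxp$ for a projection $p$, then $TGT$ controls $T\varphi T$. Hence nonzero corners of soft factors are soft.

Following Boca \cite{Boca}, we say that $M$ has the \emph{Haagerup property relative to} $B\subseteq M$ if the identity is the pointwise $\|\cdot\|_2$-limit of $B$-bimodular completely positive maps $\varphi$, with $\varphi(1)\leq 1$ and $\tau\circ\varphi\leq\tau$, which are norm limits in $\mathcal B(L^2(M))$ of finite sums of operators $\lambda(x)e_B\lambda(y)$. The case $B=\bbC$ is the Haagerup property. If a group $\Gamma$ has the Haagerup property and acts on $(B,\tau)$, then the multipliers of positive definite functions in $c_0(\Gamma)$ show that $B\rtimes\Gamma$ has the Haagerup property relative to $B$.

\begin{proposition}\label{P.soft}
A II$_1$ factor with separable predual which has the Haagerup property relative to an amenable subalgebra $B$ is soft.
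\end{proposition}

\begin{proof}
Replacing each $\varphi$ by its average with its $L^2$-adjoint, we may assume that it is a Markov map. Choose a finite sum $F$ of operators $\lambda(x)e_B\lambda(y)$ with $\|\varphi-F\|\leq1/100$. Then $G=F^*F$ controls $\varphi$, and $G$ is again such a sum. For a single term we have
\[
\langle\lambda(a)e_B\lambda(b)x,y\rangle=\tau\big(E_B(bx)E_B(a^*y)^*\big).
\]
The maps $x\mapsto E_B(bx)$ and $y\mapsto E_B(a^*y)$ are completely bounded. Since $B$ is amenable, the functional $x\otimes\bar y\mapsto\tau(xy^*)$ is bounded on $B\otimes_{\min}\overline B$ (see \cite{Con}). Therefore $\cn G<\infty$.
\end{proof}

\section{Lifting the spectral gap}\label{S.gap}

In this section and the next, $u$ is a Kazhdan tuple in $\cM$ with gap $\kappa$, and we fix a lift of $u$ to tuples in the $M_n$. The symbols $P$, $\Delta$ and $\cE$ on an $M_n$-bimodule refer to this lift. The lifts need not be Kazhdan tuples, but we shall recover a gap after a small compression.

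\subsection{Ultraproducts of vectors}

\begin{lemma}\label{L.ultra}
Let $\xi_n$ be a bounded vector in an $M_n$-bimodule $\cH_n$, with $\|m_{\xi_n}\|_2\leq1$. Then the spectral measure for $\Delta$ of the vector $\xi=(\xi_n)$ in the Hilbert space ultraproduct of the $\cH_n$ is supported on $\{0\}\cup[\kappa,1]$.
\end{lemma}

\begin{proof}
We have $\|\xi_n\|\leq1$. Bounded sequences from the $M_n$ act on the ultraproduct on both sides. For such sequences $x,y,z$,
\[
\|zx\xi y\|^2\leq\|y\|^2\lim_n\tau\big(l_{\xi_n}|z_nx_n|^2\big)\leq\|x\|^2\|y\|^2\|z\|\lim_n\|z_n\|_2 .
\]
Thus on the closed span of the vectors $x\xi y$ the left action factors through a normal action of $\cM$. The same holds on the right, so this span is a $W^*(u)$-bimodule.
\end{proof}

The next lemma turns an estimate for vectors with spread-out densities into an estimate for all vectors.

\begin{lemma}\label{L.dual}
Let $\mathcal V$ be a class of bounded vectors in $M$-bimodules which is closed under scalar multiples and finite direct sums. Let $Q\colon\mathcal V\to\mathbb R$ be additive on direct sums and satisfy $Q(c\xi)=|c|^2Q(\xi)$. Suppose that $Q(\xi)\leq\delta$ whenever $\|m_\xi\|_2\leq1$, where $\delta>0$. Then there is $e\in L^2(M)_+$ with $\|e\|_2\leq\delta$ such that $Q(\xi)\leq\tau(em_\xi)$ for all $\xi\in\mathcal V$.
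\end{lemma}

\begin{proof}
The set $K=\{m_\xi:Q(\xi)=1\}\subseteq L^2(M)_+$ is convex, and its elements have norm at least $1/\delta$. If it is empty take $e=0$. Otherwise let $m$ be the element of least norm in its closure and put $e=m/\|m\|_2^2$. Then $\tau(em')\geq1$ for all $m'\in K$, and the conclusion follows by homogeneity.
\end{proof}

\subsection{Removing a small region}
We need to remove the region where $e$ is large without disturbing any almost central vector, even one that lives in a very small corner. No rigidity is assumed in the following lemma.

\begin{lemma}\label{L.cut}
For every $h$ and $\e\in(0,1)$ there is $\delta>0$ with the following property. Suppose $u$ is a tuple of length $h$ in a tracial von Neumann algebra $M$, and $e\in L^1(M)_+$ satisfies $\tau(e)\leq\delta$. Then there is a projection $g\in M$ such that
\begin{enumerate}
\item $\tau(g)\geq1-\e$ and $geg\leq1$;
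\item $\cE(g\xi g)\leq\e$ for every vector $\xi$ in any $M$-bimodule with $\|\xi\|\leq1$ and $\cE(\xi)\leq\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma=\sqrt\e/7$. Choose a polynomial $\beta$, nonnegative on $[0,1]$, with $\int_0^1\beta\leq\e/2$ and $\beta(1/2)>32/\gamma^2$. Let $I\subseteq[1/4,3/4]$ be a nondegenerate closed interval centered at $1/2$ on which $\beta\geq32/\gamma^2$. Choose a polynomial $\chi$ such that $|\chi-1_{[1/2,1]}|$ is at most $1$ on $I$ and at most $\gamma$ on $[0,1]\setminus I$. Let $\omega(s)=\int_0^s\beta$. A small $\theta>0$, and then a much smaller $\delta$, will be chosen depending only on these data and $h$.

For self-adjoint $A\in L^1(M)$ with $A\geq1$ put $B_j=u_jAu_j^*$, $K_j=A^{-1}-B_j^{-1}$ and
\[
\Phi_j(A)=\tau(AB_j^{-1})+\tau(B_jA^{-1})-2 .
\]
If $A_k\to A$ in $L^1$, then the contractions $A_k^{-1}$ converge to $A^{-1}$ in $L^1$, hence strongly. So $\Phi_j$ is continuous. It is nonnegative, since for bounded $A$ it equals $\tau(AK_jB_jK_j)$.

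Let $a\in M_+$ and $b_j=u_jau_j^*$. In operator norm we have $(A+sa)^{-1}=A^{-1}-sA^{-1}aA^{-1}+O(s^2)$. Using the identities
\[
A^{-1}B_jA^{-1}=B_j^{-1}+2K_j+K_jB_jK_j,\qquad B_j^{-1}AB_j^{-1}=A^{-1}-2K_j+K_jAK_j,
\]
we find that the right derivative of $\Phi_j(A+sa)$ at $s=0$ is
\begin{equation}\label{E.derivative}
2\tau((b_j-a)K_j)-\tau(aK_jB_jK_j)-\tau(b_jK_jAK_j)\leq2\|a-b_j\|_1-\tau(aK_j^2).
\end{equation}

Now consider the nonnegative continuous function
\[
J(A)=\sum_j\Phi_j(A)+\theta\,\tau(\omega(A^{-1}))
\]
on the complete metric space $X=\{A\in L^1(M):A\geq A_0\}$, where $A_0=1+e$. By Ekeland's variational principle \cite{Eke} there is $A\in X$ such that
\[
\theta\|A-A_0\|_1\leq J(A_0),\qquad J(A')\geq J(A)-\theta\|A'-A\|_1\quad(A'\in X).
\]
Put $D=A^{-1}$ and $g=1_{[1/2,1]}(D)$. Since $J(A_0)\leq2h\delta+\theta\e/2$,
\[
\tau(1-g)\leq\tau(A-1)\leq\delta+2h\delta/\theta+\e/2\leq\e
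\]
if $\delta$ is small enough. Also $geg\leq g(A-1)g\leq1$. This proves (1).

Taking $A'=A+sa$, letting $s\downarrow0$ and using \eqref{E.derivative}, we obtain
\[
\sum_j\tau(aK_j^2)+\theta\,\tau(aD^2\beta(D))\leq\theta\tau(a)+2\sum_j\|a-u_jau_j^*\|_1 .
\]
By density this holds for all $a\in L^1(M)_+$. Apply it to $a=l_\xi$, where $\|\xi\|\leq1$. Since $\|l_\xi-u_jl_\xi u_j^*\|_1\leq2\|[u_j,\xi]\|$, we get
\begin{equation}\label{E.EL}
\sum_j\|K_j\xi\|^2+\theta\langle D^2\beta(D)\xi,\xi\rangle\leq\theta+8h\,\cE(\xi)^{1/2}.
\end{equation}
The identity $[u_j,D\xi]=u_jDu_j^*[u_j,\xi]-K_j\xi u_j$ then gives
\[
\cE(D\xi)^{1/2}\leq\cE(\xi)^{1/2}+\big(\theta+8h\,\cE(\xi)^{1/2}\big)^{1/2}.
\]
Apply this successively to $\xi,D\xi,D^2\xi,\dots$, up to the degree of $\chi$. We see that if $\theta$ and $\delta$ are small enough, then $\cE(\xi)\leq\delta$ implies $\cE(\chi(D)\xi)^{1/2}\leq\gamma$.

We also require $8h\sqrt\delta\leq\theta$ and $\sqrt\delta\leq\gamma$. As $s^2\beta(s)\geq2/\gamma^2$ on $I$, \eqref{E.EL} gives $\|1_I(D)\xi\|\leq\gamma$. Hence $\|(g-\chi(D))\xi\|\leq2\gamma$ and $\cE(g\xi)^{1/2}\leq3\gamma$. Passing to the conjugate bimodule gives $\cE(\xi g)^{1/2}\leq3\gamma$. Finally,
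\[
[u_j,g\xi g]=[u_j,g\xi]g+g[u_j,\xi g]-g[u_j,\xi]g ,
\]
so $\cE(g\xi g)^{1/2}\leq7\gamma$. This proves (2).
\end{proof}

\subsection{A gap in all bimodules}

\begin{proposition}\label{P.gap}
Suppose $e_n\in L^2(M_n)_+$ and $\|e_n\|_2\to0$. Then there are positive numbers $\e_n\to0$ and projections $g_n\in M_n$ such that for most $n$
\begin{enumerate}
\item $\tau(g_n)\geq1-\e_n$ and $g_ne_ng_n\leq\e_n$;
\item for every $M_n$-bimodule, the spectrum of $\Delta_{g_n}$ lies in $[0,\e_n]\cup(\kappa/2,1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
By diagonalization it suffices to obtain (1) and (2), for most $n$, with a fixed $\e\in(0,1)$ in place of $\e_n$. Let $f(s)=s\max(\kappa-s,0)$. By Lemma~\ref{L.ultra}, the supremum of $\|f(\Delta)\xi\|^2$ over all bounded vectors in $M_n$-bimodules with $\|m_\xi\|_2\leq1$ tends to $0$. Lemma~\ref{L.dual} therefore gives $e_n'\geq0$ with $\|e'_n\|_2\to0$ such that
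\[
\|f(\Delta)\xi\|^2\leq\tau(e_n'm_\xi)
\]
for all bounded $\xi$. Let $\delta<\kappa/2$ be provided by Lemma~\ref{L.cut} for $\e^2/16$, and fix $\Lambda\geq\max(1/\e,384/(\delta\kappa)^2)$. For most $n$ that lemma applies to $\Lambda(e_n+e_n')$ and gives a projection $g$. Then (1) holds, and $ge_n'g\leq1/\Lambda$.

Let $\cH$ be an $M_n$-bimodule. For a unit vector $\xi\in g\cH g$ we have $\|f(\Delta)\xi\|^2\leq2/\Lambda$, first for bounded $\xi$ and then by density. Since $f\geq\delta\kappa/4$ on $(\delta,3\kappa/4]$, the spectral measure of $\xi$ for $\Delta$ gives this interval mass at most $1/12$.

Suppose $\mu\leq\kappa/2$ is in the spectrum of $\Delta_g$. Choose unit vectors $\xi_k\in g\cH g$ with $\|\Delta_g\xi_k-\mu\xi_k\|\to0$, and put $\zeta_k=1_{[0,\delta]}(\Delta)\xi_k$. As $\cE(\xi_k)\to\mu$, the spectral mass of $\xi_k$ above $3\kappa/4$ is asymptotically at most $2/3$. So $\liminf_k\|\zeta_k\|^2\geq1/4$. On the other hand $\cE(\zeta_k)\leq\delta$, whence $\cE(g\zeta_kg)\leq\e^2/16$ and
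\[
\mu\|\zeta_k\|^2=\langle\mu\xi_k,g\zeta_kg\rangle\leq|\langle\Delta\xi_k,g\zeta_kg\rangle|+\|\Delta_g\xi_k-\mu\xi_k\|\leq\e/4+\|\Delta_g\xi_k-\mu\xi_k\| .
\]
Thus $\mu\leq\e$.
\end{proof}

\section{Central vectors in the coarse bimodule}\label{S.central}

This section contains the only use of softness.

\subsection{Deformations of minimal size}

\begin{lemma}\label{L.minimal}
Assume the $M_n$ are soft, and let $g_n$ and $\e_n$ be as in Proposition~\ref{P.gap}. Then for most $n$ the norm of $P_{g_n}$ on $g_n\cC(M_n)g_n$ is greater than $1-\kappa/2$.
\end{lemma}

\begin{proof}
Suppose that for most $n$ this norm is at most $1-\kappa/2$. We drop the index $n$ from the notation. Put $\eta=10^{-8}\kappa$. Call $(p,\varphi,G)$ \emph{admissible} if $0\neq p\leq g$ is a projection, $\varphi$ is a Markov map with $\varphi(1)\leq p$, the positive operator $G$ controls $\varphi$, and
\[
\df(p,\varphi)\leq\eta\,\tau(p).
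\]
The \emph{size} of such a triple is $\cn G/\tau(p)$.

For most $n$ there are admissible triples of finite size. To see this, let $T(x)=gxg$ and let $\varphi$ run through the net in the definition of softness. By \eqref{E.defect}, $\df(g,T\varphi T)$ converges to $\frac1{2h}\sum_j(\tau(g)-\|gu_jg\|_2^2)\leq\tau(1-g)$, and this is $o(1)$.

Every admissible triple has size at least $1/4$. Indeed $\langle\varphi p,p\rangle\geq(1-\eta)\tau(p)$, so $\|\varphi p\|_2\geq(1-\eta)\|p\|_2$ and therefore $\cn G\geq\langle Gp,p\rangle\geq\tau(p)/4$.

Choose an admissible triple $(p,\varphi,G)$ whose size is less than twice the infimum of all sizes. We shall construct an admissible triple whose size is $o(1)$ times as large, which is a contradiction. Let $t=\tau(p)$, which may tend to zero, and let $\xi$ be a vector for $\varphi$. Call a sequence of vectors \emph{almost central} if its energy is $o(t)$.

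\smallskip\noindent\emph{Step 1: averaging.}
Choose integers $r=r_n\to\infty$ with $r_n\e_n\to0$ and put $\xi_1=P_g^r\xi$. We have $(1-\eta)t\leq\|\xi\|^2\leq t$ and $\cE(\xi)\leq\eta t$. By the gap in the spectrum of $\Delta_g$,
\[
\cE(\xi_1)\leq\big(\e_n+(1-\kappa/2)^{2r}\big)t,\qquad
\|\xi_1-\xi\|\leq\big(r\e_n+\sqrt{2\eta/\kappa}\,\big)\sqrt t .
\]
So $\xi_1$ is almost central and, for most $n$,
\begin{equation}\label{E.mass}
0.999\,t\leq\|p\xi_1\|^2\leq\|\xi_1\|^2\leq t .
\end{equation}

Write $P_g^r\zeta=\sum_kc_ka_k\zeta a_k^*$, where the $c_k$ are probability weights and each $a_k$ is a product of $r$ elements of $\{g,gu_1g,\dots,gu_hg\}$. By Lemma~\ref{L.average}, $\xi_1$ is a vector for the Markov map $\varphi_1=\sum c_kc_lT_{kl}^*\varphi T_{kl}$, and $\varphi_1(1)\leq g$. By concavity of the square root, $\varphi_1$ is controlled by $G_1=\sum c_kc_lT_{kl}^*GT_{kl}$.

Let $Z=\sum c_ka_k\otimes\bar a_k$. The functional $x\otimes\bar y\mapsto\langle G_1x,y\rangle$ is the corresponding functional for $G$, composed with $z\mapsto Z^*zZ$. The minimal norm of $Z$ is the norm of $P_g^r$ on $g\cC(M)g$. Our assumption therefore gives
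\begin{equation}\label{E.shrink}
\cn{G_1}\leq(1-\kappa/2)^{2r}\cn G=o(1)\cn G .
\end{equation}
It remains to make $\varphi_1$ nearly unital on some corner, at a bounded cost in size.

\smallskip\noindent\emph{Step 2: choosing the corner.}
Sums and products of almost central contractions in $M$ are almost central. If $x$ is an almost central contraction, then so is $\varphi_1(x)$. Indeed, $u_j\xi_1u_j^*$ is a vector for the map $y\mapsto u_j\varphi_1(u_j^*yu_j)u_j^*$, so
\[
\|u_j\varphi_1(x)u_j^*-\varphi_1(u_jxu_j^*)\|_1\leq2\|\xi_1\|\,\|[u_j,\xi_1]\|=o(t).
\]
This element has operator norm at most $2$, so the square of its $2$-norm is also $o(t)$; and $\varphi_1$ is a contraction on $L^2(M)$. Moreover, if $x$ is an almost central positive contraction with $\tau(x)=O(t)$, then by \eqref{E.coarea} every fixed nondegenerate subinterval of $(0,1)$ contains some $s=s_n$ for which $1_{(s,1]}(x)$ is almost central.

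Let $a=\varphi_1(1)$. By \eqref{E.mass}, $\tau(a)\leq t$ and $\tau(a^2)\geq\tau(ap)^2/t\geq0.998\,t$. Choose $s\in[0.8,0.9]$ so that $q_0=1_{(s,1]}(a)$ is almost central. Then
\[
q_0\leq g,\qquad \tau(q_0)\leq1.25\,t,\qquad \tau(a(1-q_0))\leq10\,\tau(a-a^2)\leq0.02\,t .
\]
For a projection $q$ put $W(q)=\tau(q\varphi_1(q))=\|q\xi_1q\|^2$. Thus $W(q)\leq\tau(q)$, and
\[
W(q_0)\geq\|\xi_1\|^2-2\tau(a(1-q_0))\geq0.95\,t .
\]

Fix an integer $L\geq200/\eta$. For $i<L$ define recursively
\[
b_i=q_i\varphi_1(q_i)q_i,\qquad q_{i+1}=1_{(s_i,1]}(b_i)\leq q_i,
\]
where $s_i\in[0.1,0.2]$ is chosen so that $q_{i+1}$ is almost central. This is possible because $L$ does not depend on $n$. By symmetry and positivity of $\varphi_1$,
\[
W(q_{i+1})\geq W(q_i)-2\tau\big(b_i(q_i-q_{i+1})\big)\geq W(q_i)-0.4\,\tau(q_i-q_{i+1}).
\]
Summing, we find $\tau(q_i)\geq W(q_i)\geq0.45\,t$ for all $i$. Choose $i<L$ with $\tau(q_i-q_{i+1})\leq1.25\,t/L$, and write $q=q_i$, $q'=q_{i+1}$ and $b=b_i$.

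\smallskip\noindent\emph{Step 3: normalizing.}
The element $z=(q-b)q'$ is almost central and $0\leq z\leq0.9\,q$. Since $u_jzu_j^*-z$ has support of trace $O(t)$, its $1$-norm is $o(t)$. By the Powers--St\o rmer inequality, $z^{1/2}$ is almost central. Put $T(x)=qxq$ and
\[
\psi(x)=T\varphi_1T(x)+z^{1/2}xz^{1/2}.
\]
Then $\psi(1)=b+z\leq q$, so $\psi$ is a Markov map, and $q\xi_1q\oplus z^{1/2}$ is a vector for it. This vector is almost central, because $q$, $\xi_1$ and $z^{1/2}$ are and the densities of $\xi_1$ are at most $1$. Therefore
\[
\df(q,\psi)=\tau((q-b)(q-q'))+o(t)\leq1.25\,t/L+o(t).
\]
By \eqref{E.power}, for most $n$ we have $\df(q,\psi^{50})\leq0.45\,\eta t\leq\eta\,\tau(q)$.

With $G_2=TG_1T$ we have $\|\psi v\|_2\leq0.91\|v\|_2+\langle G_2v,v\rangle^{1/2}$. Iterating gives
\[
\|\psi^{50}v\|_2\leq0.91^{50}\|v\|_2+\sum_{k=0}^{49}\langle G_2\psi^kv,\psi^kv\rangle^{1/2}.
\]
As $0.91^{50}<1/100$, the operator $G_3=50\sum_{k=0}^{49}\psi^kG_2\psi^k$ controls $\psi^{50}$. Thus $(q,\psi^{50},G_3)$ is admissible. By \eqref{E.cb} and \eqref{E.shrink} its size is at most
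\[
\frac{2500\,\cn{G_1}}{0.45\,t}=o(1)\,\frac{\cn G}{t},
\]
which is the promised contradiction.
\end{proof}

\subsection{Spreading out the vectors}
Lemma~\ref{L.minimal} produces vectors of small energy, but they could be concentrated in corners that disappear in the ultraproduct. The freedom to choose $e_n$ in Proposition~\ref{P.gap} lets us rule this out.

\begin{proposition}\label{P.coarse}
Assume the $M_n$ are soft. Then there are a constant $C$ and unit vectors $\zeta_n$, each in a finite direct sum of copies of $\cC_0(M_n)$, such that $\|l_{\zeta_n}\|_2\leq C$ and $\cE(\zeta_n)\to0$.
\end{proposition}

\begin{proof}
Let $\delta_n$ be the supremum of $\kappa\|\xi\|^2-\cE(\xi)$ over all $\xi$ in finite direct sums of copies of $\cC_0(M_n)$ with $\|m_\xi\|_2\leq1$. Suppose $\delta_n\to0$. By Lemma~\ref{L.dual} there are $e_n\geq0$ with $\|e_n\|_2\to0$ such that
\[
\cE(\xi)\geq\kappa\|\xi\|^2-\tau(e_nm_\xi)\qquad(\xi\in\cC_0(M_n)).
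\]
Apply Proposition~\ref{P.gap} to these $e_n$. Then $\Delta_{g_n}\geq\kappa-2\e_n$ on $g_n\cC(M_n)g_n$ for most $n$, contradicting Lemma~\ref{L.minimal}.

We can therefore choose $\xi_n$ with $\|m_{\xi_n}\|_2\leq1$ such that $\xi=(\xi_n)$ satisfies $\cE(\xi)<\kappa\|\xi\|^2$. By Lemma~\ref{L.ultra} the component of $\xi$ in $\ker\Delta$ is nonzero. So as $k\to\infty$ the vectors $P^k\xi$ converge to a nonzero vector of energy zero. By convexity, $l_{P^k\xi_n}$ is dominated by an average of unitary conjugates of $l_{\xi_n}$, and hence has $2$-norm at most $1$. Let $k=k_n$ tend to infinity sufficiently slowly, and normalize $P^{k_n}\xi_n$.
\end{proof}

\section{Property (T), matrix algebras, and elementary equivalence}\label{S.main}

In this section we prove the main theorem and derive its consequences for theories.

\subsection{Matrix algebras}
We use the following theorem of Popa \cite{Po95}: an ultrapower of a II$_1$ factor $M$ with separable predual contains a Haar unitary which is free from $M$.

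\begin{lemma}\label{L.corner}
Assume the $M_n$ are soft and $u$ is a Kazhdan tuple in $\cM$. Then there are finite-dimensional *-subalgebras $A_n\subseteq M_n$, with units $p_n$, such that $p=(p_n)$ is nonzero, commutes with $u$, and satisfies $u_jp\in\prod_{\cU}A_n$ for all $j$.
\end{lemma}

\begin{proof}
Let $\zeta_n$ be as in Proposition~\ref{P.coarse}. We first work in one factor $M=M_n$. The components $T_1,T_2,\dots$ of $\zeta=\zeta_n$ are finitely many finite rank operators on $L^2(M)$ whose ranges lie in $M$. Put $S=(\sum T_kT_k^*)^{1/2}$. This is a unit vector in $\cC(M)$, and the Powers--St\o rmer inequality gives $\|[u_j,S]\|^2\leq2\|[u_j,\zeta]\|$. Thus $\cE(S)\to0$.

Write $S^2=\int_0^\infty1_{(s,\infty)}(S^2)\,ds=\sum_ic_i\Pi_i$, where the $\Pi_i$ are the finitely many nonzero projections occurring in the integral and $c_i>0$. Let $x_{i1},\dots,x_{id_i}\in M$ be an orthonormal basis for the range of $\Pi_i$. Then
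\[
\sum_ic_id_i=1,\qquad\sum_{i,k}c_ix_{ik}x_{ik}^*=l_\zeta,\qquad\sum_ic_i\cE(\Pi_i)\to0,
\]
the last by \eqref{E.coarea}. Choose a unital subalgebra $B=\bigoplus_iM_{d_i}(\bbC)$ of $M$ with matrix units $e^i_{kl}$ such that $\tau(e^i_{kk})=c_i$. Define contractions
\[
v_j=\sum_{i,k,l}\langle u_jx_{ik},x_{il}\rangle e^i_{lk}\in B .
\]
The element corresponding to $u_j^*$ is $v_j^*$.

Let $w$ be a Haar unitary free from $M$ in an ultrapower of $M$, and put
\[
X=\sum_{i,k}x_{ik}we^i_{1k},\qquad f_i=we^i_{11}w^*.
\]
With $y_{ik}=(1-\Pi_i)(u_jx_{ik})$ we have $u_jX-Xv_j=\sum y_{ik}we^i_{1k}$. The $f_i$ are free from $M$, so
\[
\|X\|_2^2=\sum_ic_id_i=1,\qquad
\|u_jX-Xv_j\|_2^2=\sum_{i,k}c_i\|y_{ik}\|_2^2\leq\sum_ic_i\|[u_j,\Pi_i]\|^2\to0 .
\]
Moreover $XX^*=\sum x_{ik}f_ix_{ik}^*$, and for $y\in M$ freeness gives
\[
\tau(f_iyf_{i'}y^*)=c_ic_{i'}\|y\|_2^2+(\delta_{ii'}c_i-c_ic_{i'})|\tau(y)|^2 .
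\]
Summing this over $y=x_{ik}^*x_{i'k'}$ yields $\|X\|_4^4\leq\|l_\zeta\|_2^2+1\leq C^2+1$. By \L o\'s's theorem we may replace $w$ by a unitary of $M_n$ while changing each of these quantities by less than $1/n$.

We have obtained $B_n\subseteq M_n$, contractions $v_j\in\prod_{\cU}B_n$, and $X_n\in M_n$. The bound on the $4$-norms shows that $X_n1_{[0,R]}(|X_n|)$ is within $O(1/R)$ of $X_n$ in $2$-norm, uniformly in $n$. Hence the $X_n$ define a unit vector $X\in L^2(\cM)$ with $u_jX=Xv_j$ for all $j$, and so also $u_j^*X=Xv_j^*$. Let $V$ be the partial isometry in the polar decomposition of $X$. Then $u_jV=Vv_j$, and $f=V^*V$ is a nonzero projection in the von Neumann algebra $\mathcal N=\{v_1,\dots,v_h\}'\cap\cM$.

The projection $f$ need not commute with $\prod_{\cU}B_n$, so we replace it by one that is better placed. The algebra $\mathcal N$ contains $\prod_{\cU}(B_n'\cap M_n)$. Since $(B_n'\cap M_n)'\cap M_n=B_n$, averaging over unitaries gives
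\[
\|x-E_{B_n}(x)\|_2\leq\sup\{\|[x,y]\|_2:y\in U(B_n'\cap M_n)\}\qquad(x\in M_n).
\]
Therefore the center of $\mathcal N$ lies in $\prod_{\cU}B_n$. Choose an integer $k$ and a nonzero central projection $z$ of $\mathcal N$ on which the center-valued trace of $f$ is at least $1/k$. Lift $z$ to projections $z_n\in B_n$. Each $B_n'\cap M_n$ is a direct sum of II$_1$ factors, so it contains a unital copy of $M_k(\bbC)$; let $q_n$ be a minimal projection of this copy. Then $q=(q_n)\in\mathcal N$ has center-valued trace $1/k$. By comparison there is $V'\in\mathcal N$ with $V'^*V'=qz\neq0$ and $V'V'^*\leq f$.

The partial isometry $VV'$ has initial projection $qz$ and satisfies $u_jVV'=VV'v_j$. Its final projection $p$ commutes with $u$. Extend $VV'$ to a unitary $(U_n)\in\cM$ and put $A_n=U_n(z_nB_nz_nq_n)U_n^*$. Since $u_jp=VV'v_j(VV')^*$, these algebras are as required.
\end{proof}

\begin{theorem}\label{T.main}
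Suppose that each $M_n$ is soft; in particular, each $M_n$ may be a II$_1$ factor with the Haagerup property, or with the Haagerup property relative to an amenable subalgebra. Let $N\subseteq\prod_{\cU}M_n$ be a II$_1$ subfactor with property (T), or more generally a von Neumann subalgebra generated by a Kazhdan tuple. Then there are unital finite-dimensional subfactors $A_n\subseteq M_n$ such that $N\subseteq\prod_{\cU}A_n$.
\end{theorem}

\begin{proof}
By Example~\ref{Ex.T} we may assume $N=W^*(u)$ for a Kazhdan tuple $u$. Let $\alpha$ be the supremum of $\lim\tau(p_n)$ over all sequences of finite-dimensional *-subalgebras $A_n\subseteq M_n$, with units $p_n$, such that
\[
\|[u_{j,n},p_n]\|_2+\dist_2(u_{j,n}p_n,A_n)\to0\qquad\text{for all }j.
\]
Here $(u_{j,n})$ is a lift of $u_j$. By diagonalization the supremum is attained, say by $A_n$ and $p=(p_n)$. If $\alpha<1$, then $u(1-p)$ is a Kazhdan tuple in the ultraproduct of the soft factors $(1-p_n)M_n(1-p_n)$. Lemma~\ref{L.corner} gives subalgebras $\tilde A_n$ of these corners, and the algebras $A_n\oplus\tilde A_n$ contradict the definition of $\alpha$.

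So $\alpha=1$, and $N\subseteq\prod_{\cU}A_n$. Each $A_n$ lies in a unital hyperfinite subfactor of $M_n$, and the elements $E_{A_n}(u_{j,n})$ are therefore within $1/n$ of a unital finite-dimensional subfactor. Replace $A_n$ by this subfactor.
\end{proof}

\subsection{Theories}
We work in the language of tracial von Neumann algebras of \cite{FHS}. Let $\bT_{\mathrm{soft}}$ be the set of sentences that evaluate to zero in every soft factor. Its models are II$_1$ factors. They include all ultraproducts of soft factors, and all factors elementarily equivalent to one.

\begin{theorem}\label{T.theory}
Suppose $Q\models\bT_{\mathrm{soft}}$ and $N\subseteq Q$ is generated by a Kazhdan tuple. Then $N$ is Connes embeddable and $N'\cap Q$ has no minimal projections.
\end{theorem}

\begin{proof}
Let $u$ be the tuple, and let $p$ be any nonzero projection in $N'\cap Q$. By the downward L\"owenheim--Skolem theorem there is a separable elementary submodel $Q_0$ of $Q$ containing $u$ and $p$.

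Given sentences $\sigma_1,\dots,\sigma_k$ and $\e>0$, some soft factor assigns to each $\sigma_i$ a value within $\e$ of $\sigma_i^Q$. Otherwise the sentence $\max(0,\e-\max_i|\sigma_i-\sigma_i^Q|)$ would belong to $\bT_{\mathrm{soft}}$ and take the value $\e$ in $Q$. Since the language is separable, \L o\'s's theorem provides soft factors $M_n$ such that $\cM=\prod_{\cU}M_n$ is elementarily equivalent to $Q$. By countable saturation we may regard $Q_0$ as an elementary submodel of $\cM$ (see \cite[\S4]{FHS} for these facts). Theorem~\ref{T.main} now shows that $N$ is Connes embeddable.

Apply Theorem~\ref{T.main} also to the tuple $up$ in $p\cM p$. The relative commutant of a finite-dimensional subfactor of a II$_1$ factor contains a unitary of trace zero, and hence so does $N'\cap p\cM p$. By elementarity there are contractions $x_k\in pQ_0p$ with
\[
\tau(x_k)\to0,\qquad\|x_k\|_2^2\to\tau(p),\qquad\cE(x_k)\to0 .
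\]
The gap of $\Delta$ on $L^2(pQp)$ implies that the distance from $x_k$ to $N'\cap pQp$ tends to zero. So $N'\cap pQp\neq\bbC p$, and $p$ is not minimal.
\end{proof}

Recall that a II$_1$ factor is \emph{locally universal} if every II$_1$ factor with separable predual embeds into its ultrapower.

\begin{corollary}\label{C.ee}
Let $M$ be a II$_1$ factor with separable predual which has the Haagerup property, or the Haagerup property relative to an amenable subalgebra. Then $M$ is not elementarily equivalent to any of the following:
\begin{enumerate}
\item a II$_1$ factor with property (T), or one containing an irreducible subfactor with property (T);
\item a tracial ultraproduct of matrix algebras;
\item a locally universal II$_1$ factor.
\end{enumerate}
The same holds for any ultraproduct of such factors $M$.
\end{corollary}

\begin{proof}
By Proposition~\ref{P.soft} it suffices to show that the listed algebras are not models of $\bT_{\mathrm{soft}}$. For (1) this is immediate from Theorem~\ref{T.theory}.

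For (2) we use a well-known construction (cf.\ \cite{Pet}). Consider $\prod_{\cU}M_{k_n}(\bbC)$, where we may assume $k_n\to\infty$. For a prime $\ell$, the doubly transitive action of $\SL_3(\bbZ)$ on the projective plane over $\mathbb F_\ell$ gives an irreducible representation of dimension $\ell^2+\ell$. By the prime number theorem we can choose primes $\ell_n$ with $\ell_n^2+\ell_n\leq k_n$ for most $n$ and $(\ell_n^2+\ell_n)/k_n\to1$. Adding trivial representations, we obtain a homomorphism of $\SL_3(\bbZ)$ into the unitary group of the ultraproduct. By property (T) its relative commutant is the ultraproduct of the commutants, which is $\bbC$. So Theorem~\ref{T.theory} applies.

For (3), there is a II$_1$ factor with separable predual which is not Connes embeddable \cite{MIP}, and every II$_1$ factor with separable predual embeds into one with property (T) \cite[Theorem~A]{CDI}. The ultrapower of a locally universal factor thus contains a property (T) factor which is not Connes embeddable. By Theorem~\ref{T.theory} this ultrapower, and hence the factor itself, is not a model of $\bT_{\mathrm{soft}}$.
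\end{proof}

By \L o\'s's theorem, no ultrapower of $M$ is isomorphic to an ultrapower of one of the listed algebras, whatever the ultrafilters and whether or not the Continuum Hypothesis holds.

\section{Concluding Remarks}

We end with a finitary form of the main theorem, an application to groups, and a question.

\subsection{A uniform statement}
Since the factors in Theorem~\ref{T.main} may vary with $n$, the usual argument by contradiction gives the following.

\begin{corollary}
For every Kazhdan tuple $u$ and $\e>0$ there are $k$ and $\delta>0$ with the following property. If $v$ is a tuple in a soft factor $M$ whose moments of order at most $k$ are within $\delta$ of those of $u$, then there is a finite-dimensional subfactor $A\subseteq M$ with $\dist_2(v_j,A)<\e$ for all $j$. \qed
\end{corollary}

The constants do not depend on $M$. In particular, Theorem~\ref{T.main} holds for countably incomplete ultrafilters on arbitrary index sets.

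\subsection{Hyperlinear groups}
A group is hyperlinear if it embeds into the unitary group of a tracial ultraproduct of matrix algebras. One could try to enlarge this class by allowing factors with the Haagerup property in place of matrix algebras. For groups with property (T) nothing is gained: by Example~\ref{Ex.T} and Theorem~\ref{T.main}, such a group embeds into the unitary group of an ultraproduct of soft factors if and only if it is hyperlinear. Our results do not decide whether soft factors are themselves Connes embeddable.

\subsection{Nonamenable base algebras}
Amenability of $B$ in Proposition~\ref{P.soft} allowed us to measure size by a norm that is not increased by composition with Markov maps. We do not have a substitute for this norm when $B$ is arbitrary.

\begin{question}
Suppose $M$ has the Haagerup property relative to a subfactor $B$, and $N\subseteq M^{\cU}$ has property (T). Are there a nonzero projection $p\in N'\cap M^{\cU}$ and amplifications $B^{t_n}$ of $B$ such that $Np$ embeds into $\prod_{\cU}B^{t_n}$?
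\end{question}

\end{document}
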